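# Floer barcodes are C⁰-continuous on every closed symplectic manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mod 2 Floer barcode of a Hamiltonian diffeomorphism, taken up to shift, is locally Lipschitz for the $C^0$ distance on every closed symplectic manifold. We solve the displaced disks problem in the same generality, and deduce that the group of Hamiltonian homeomorphisms never has a dense conjugacy class. These results follow from a $C^0$ estimate for the spectral norm taken modulo units of quantum homology.

## 1. Introduction

Let $(M^{2n},\omega)$ be closed and connected, with $n\ge1$. Put $d(\phi,\psi)=\max_x d(\phi x,\psi x)$, and let $\overline{\mathrm{Ham}}$ be the closure of $\mathrm{Ham}(M,\omega)$ in $\mathrm{Homeo}(M)$. We consider two questions.

* **The barcode problem.** Does the Floer barcode of $\phi$, up to shift, depend $C^0$-continuously on $\phi$?
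* **The displaced disks problem** (Béguin–Crovisier–Le Roux; see [Sey2, BHS, K]). Can elements of $\overline{\mathrm{Ham}}$ arbitrarily close to the identity displace symplectically embedded balls of a fixed radius? The embedding may vary. The motivation was to decide whether $\overline{\mathrm{Ham}}$ has a dense conjugacy class.

### Previous results

Both questions have been settled in the cases where the spectral norm $\gamma$ is known to be $C^0$-continuous:

* surfaces, by Seyfaddini [Sey1, Sey2] and Le Roux–Seyfaddini–Viterbo [LSV];
* symplectically aspherical manifolds, by Buhovsky–Humilière–Seyfaddini [BHS];
* $\mathbb{C}P^n$, by Shelukhin [Sh];
* negative monotone manifolds, by Kawamoto [K].

The passage from $\gamma$ to barcodes is due to Kislev–Shelukhin [KS]. Kawamoto also showed that if $\omega(\pi_2M)$ is discrete, then the spectral norm of a path with $C^0$-small endpoint is close to $\omega(\pi_2M)$. The same four cases are listed as the known ones in [AS], from October 2026.

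### New results

All Floer theory below has $\mathbb F_2$ coefficients. Let $QH$ be the Floer (quantum) homology ring and let $c(a,H)$ denote spectral invariants. Put $\bar H_t=-H_{-t}$. Recall that $\gamma(\phi)$ is the infimum of $c(1,H)+c(1,\bar H)$ over all $H$ generating $\phi$. Define
$$\hat\gamma(H)=\inf\{c(a,H)+c(a^{-1},\bar H)\ :\ a\in QH\text{ homogeneous and invertible}\}.$$

**Theorem A.** *For every closed $(M,\omega)$ there are $C,\delta_0>0$ such that*
$$\hat\gamma(H)\le C\,d(\phi_H,\mathrm{id})\qquad\text{whenever } d(\phi_H,\mathrm{id})\le\delta_0 .$$

Only the time-one map is assumed to be small.

**Theorem B.** *For every closed $(M,\omega)$ the following hold.*

1. *If $d(\phi,\psi)\le\delta_0$, then the barcodes of $\phi$ and $\psi$, up to shift, have bottleneck distance at most $C\,d(\phi,\psi)$. Their boundary depths differ by at most the same amount. Hence both invariants extend continuously to $\overline{\mathrm{Ham}}$, the barcode taking values in the completed space of barcodes up to shift.*
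2. *There is $c>0$ such that any $\phi\in\overline{\mathrm{Ham}}$ displacing a symplectically embedded closed ball of radius $r$ satisfies $d(\phi,\mathrm{id})\ge c\,r^2$.*
3. *$\hat\gamma(H)$ depends only on $\phi_H$, and $\hat\gamma$ extends to a continuous, nondegenerate, conjugation-invariant norm on $\overline{\mathrm{Ham}}$. In particular $\overline{\mathrm{Ham}}$ has no dense conjugacy class.*
4. *If $c_1|_{\pi_2M}=0$, or if $M$ is the monotone $S^2\times S^2$, then $\hat\gamma=\gamma$. So the spectral norm itself is locally $C^0$-Lipschitz.*

Part 4 covers all Calabi–Yau manifolds, with arbitrary periods. We do not prove continuity of $\gamma$ itself in general.

For semipositive $M$, which includes all $M$ of dimension at most six, only classical Floer theory is used. For general $M$ we rely on the construction of Bai–Xu [BX]. Section 2 states exactly what is needed.

### Method

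The starting point is Usher's work on twisted geodesic flows [U]. When $\omega(\pi_2M)$ is dense, action values say almost nothing. Usher instead works at chain level in a small action window. He confines low-energy cylinders by an estimate that is independent of the wild part of the Hamiltonian, deduces a block structure on the Floer complex, and finishes by inverting a triangular chain map.

Here the wild part is the whole isotopy from $\mathrm{id}$ to $\phi$. We compress it into a short time interval and add a small Morse function, the latter as in [BHS]. We prove that moving against the gradient flow costs a definite amount of energy, whatever the isotopy.

The low-energy Floer complex is then governed by a local system on $M$. Products and duality show that this local system has rank one. A Betti number comparison for all powers of $\phi$ shows that it is trivial. Its fundamental class gives the required unit $a$. The local system is inspired by [FSS], and the Betti number comparison by Ono's proof of the flux conjecture [On].

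## 2. Floer-theoretic input

We use $\omega(X_G,\cdot)=-dG$ and the action $\int G\,dt-\int\omega$. A compatible almost complex structure $J$, depending only on $(M,\omega)$, is chosen in §5.1. We use its metric, so that $X_G=J\nabla G$. Put $\Gamma=\omega(\pi_2M)$ and $N=\dim H_*(M;\mathbb F_2)$.

Let $\Lambda$ be the universal Novikov field over $\mathbb F_2$, with valuation $\nu(T^\lambda)=\lambda$. For a vector or matrix, $\nu$ is the least valuation of an entry. A basis is *orthonormal* if it defines the same $\nu$ as the given basis.

For nondegenerate $G$, the space $CF(G)$ has the contractible 1-periodic orbits as a $\Lambda$-basis. It is graded by
$$(\mathbb R\oplus\mathbb Z)/\{(\omega(A),2c_1(A)):A\in\pi_2M\}.$$
An orbit has degree (action, index), and $T^\lambda$ has degree $(\lambda,0)$. The index is normalized so that the unit has degree zero. "Homogeneous" refers to this grading.

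Let $\Sigma$ be a genus zero Riemann surface with cylindrical ends, with inputs at $s\to-\infty$. Let $K\in\Omega^1(\Sigma;C^\infty(M))$ have the form $G_t\,dt$ on each end, where $G$ depends on the end. Solutions of $(du-X_K)^{0,1}=0$ are counted with weight $T^{w(u)}$. Here $w(u)$ is the total input action minus the output action, for cappings compatible with $u$. The energy $E(u)=\frac12\int|du-X_K|^2$ satisfies
$$|w(u)-E(u)|\le\|R_K\|:=\int_\Sigma\max_M|R_K|,\tag{1}$$
where $R_K$ is the curvature. We use the following facts.

**(F1)** The disc, the cylinder, the pair of pants, and the cylinder with two inputs define chain-level operations: the unit, continuation maps, products, and pairings $\langle\,,\rangle$. Continuation identifies all the groups $H(CF(G))$ with one unital associative algebra $QH$. As a graded vector space, $QH\cong H_*(M;\Lambda)$.

**(F2)** The following hold up to chain homotopy.

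* A composite of continuation maps is a continuation map, and so is multiplication by the unit on either side.
* A pairing composed with a continuation map is a pairing.
* $(xy)z=x(yz)$ and $\langle xy,z\rangle=\langle x,yz\rangle$.

Each homotopy counts solutions along a chosen path of data joining the two sides. Composites correspond to broken surfaces.

**(F3)** A term $T^w$ occurs in the differential, an operation, or a homotopy only if there is a solution of weight $w$ with the given asymptotics. The solution may be broken and may carry sphere bubbles.

**(F4)** The translation-invariant cylinder, regarded either as a map $I:CF(G)\to CF(G)$ or as a pairing of $CF(\bar G)$ with $CF(G)$, has matrix $\mathrm{id}+Q$ with $\nu(Q)>0$.

For semipositive $M$ these facts are classical [HS, PSS, MS], using a generic $J$ and arbitrarily small Hamiltonian perturbations. For general $M$, the operations and their relations are constructed over $\mathbb Z$ in [BX] (see §1.1 there), and we reduce mod 2. Properties (F3) and (F4) are features of the counting: empty moduli spaces contribute zero, and stationary cylinders, which are regular, contribute one.

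By (F4), $I$ is invertible. Hence a homotopy $h$ from $I^2$ to $I$ gives a homotopy $I^{-1}h$ from $I$ to the identity. If $I$ is block triangular modulo some $T^r$, then so is $I^{-1}=\sum Q^j$. We may therefore replace $I$ by the identity in the filtered arguments below.

Spectral invariants are given by $c(a,G)=-\max\{\nu(x):[x]=a\}$. We use their standard properties: Hofer continuity, spectrality for nondegenerate $G$, homotopy and conjugation invariance, $c(1,0)=0$, and
$$c(aa',G\#G')\le c(a,G)+c(a',G').$$

By Usher–Zhang [UZ], $CF(G)$ has a homogeneous orthonormal basis
$$b_j,\ b'_j,\ z_1,\dots,z_N\qquad\text{with}\qquad \partial b_j=T^{\beta_j}b_j',\quad\partial z_l=0.\tag{2}$$
The *barcode* records the lengths $\beta_j$, the $N$ infinite bars, and their starting points in $\mathbb R/\Gamma$. The *boundary depth* is $\beta(G)=\max\beta_j$, or zero if there are no finite bars.

We also use the stability theorem of [UZ]. Suppose that two complexes are homotopy equivalent by maps raising action by at most $b/2$ and homotopies raising it by at most $b$. Then their barcodes, and their boundary depths, are within $b$ of each other. In particular $\beta$ extends continuously to degenerate $G$.

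## 3. Low-energy solutions

Sections 3–5 prove the following statement.

**Proposition 1.** *Suppose that $d(\phi_{H_i},\mathrm{id})\le\delta_i$, where $\delta_i,\epsilon_i>0$, $\epsilon_i\to0$ and $\delta_i/\epsilon_i\to0$. Then, along a subsequence, $\hat\gamma(H_i)=O(\epsilon_i)$ and $\beta(H_i)=O(\epsilon_i)$.*

**Proof of Theorem A from Proposition 1.** If the theorem fails, there are $H_i$ with $d_i:=d(\phi_{H_i},\mathrm{id})\le1/i$ and $\hat\gamma(H_i)>i\,d_i$. Put
$$\mu_i=\min(1,\hat\gamma(H_i)),\qquad\delta_i=\mu_i/i,\qquad\epsilon_i=\mu_i/\sqrt i.$$
Then $d_i\le\delta_i$ and $\hat\gamma(H_i)\ge\sqrt i\,\epsilon_i$, contradicting Proposition 1. ∎

We now fix sequences as in Proposition 1 and usually omit the index $i$. **Constants never depend on $i$.**

### 3.1. Floer data

Let $\kappa=\max_{t\in[0,1]}\|d(\phi_H^t)^{-1}\|\ge1$. Reparametrizing the isotopy does not change $\kappa$, $\hat\gamma$ or $\beta$. So we may assume that $H_t$, for $t\in\mathbb R/\mathbb Z$, vanishes outside
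$$W=[\tfrac12-\eta,\tfrac12+\eta],\qquad\text{where }\kappa^2\eta\le\delta^2.\tag{3}$$

A *label* is a pair $(k,g)$, with $k\in\mathbb Z$ and $g$ a Morse function, both independent of $i$. Its Hamiltonian is
$$G^{k,g}_t=kH_{kt}+\epsilon g .$$

We tacitly add the perturbations needed for nondegeneracy and transversality. They are chosen after $H$ and $\eta$, have $C^1$-norm at most $\delta$, and change each $\|R_K\|$ by at most $\delta$. We preserve the identity $\overline{G^{k,g}}=G^{-k,-g}$.

A *pattern* is a surface $\Sigma$ with labelled ends, together with the following data, all independent of $i$:

* an embedded tree, the *spine*, meeting each end in the ray $t=0$;
* a smooth map $\theta:\Sigma\to\mathbb R/\mathbb Z$ that vanishes on the spine and equals $kt$ on an end labelled $(k,g)$;
* a form $F\in\Omega^1(\Sigma;C^\infty(M))$ that equals $g\,dt$ on such an end and satisfies $d\theta\wedge F=0$.

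A pattern defines the connection
$$K=H_\theta\,d\theta+\epsilon F.$$
The first summand is flat. The mixed curvature term vanishes because $d\theta\wedge F=0$. Thus
$$\|R_K\|\le C\epsilon.\tag{4}$$

The complement of the spine is a disc. So $\theta$ exists whenever the sum of the input $k$'s equals the output $k$ (or zero, if there is no output), and it is unique up to homotopy. For $F$ we may cut off $g\,dt$ on each end by a function of $s$.

Gluing patterns gives a pattern. Two patterns with the same labelled ends, in the same cyclic order around the spine, are joined by a path of patterns. To see this, first cut $F$ off outside the ends, and then deform the spine, the complex structure and $\theta$. Hence we can define all the operations and homotopies of §2 using patterns, and we do so.

For any one operation or homotopy, the domains are then unions of two kinds of pieces.

* *Tubes* are cylinders of arbitrary length, possibly infinite or broken, carrying $G^{k,g}dt$.
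* *Bodies* are compact connected pieces. They are bounded in number and vary in a compact family independent of $i$. Each boundary circle has a collar of length one that is a tube, and the spine connects the boundary circles inside the body.

Sphere bubbles can be discarded in the estimates that follow.

### 3.2. The estimate

**Lemma 2.** *Fix a label $(k,g)$ and $\psi\in C^\infty(M)$. Let $S=\{t:kt\notin W\}$. For a solution $u$ on a tube with this label, put*
$$e(s)=\int_0^1|\partial_su|^2dt,\qquad\Psi(s)=\int_S\psi(u(s,t))\,dt.$$
*Then*
$$\operatorname{diam}u(\{s\}\times S)\le C\big(\sqrt{e(s)}+\epsilon\big),\tag{5}$$
$$\big|\Psi'(s)+\epsilon\langle\nabla\psi,\nabla g\rangle(u(s,0))\big|\le C\big(\delta+\epsilon^2+e(s)\big).\tag{6}$$

**Proof.** Fix $s$ and put $\zeta=\partial_tu-kX_{H_{kt}}(u)$. Floer's equation gives
$$\partial_su=-J\zeta-\epsilon\nabla g+O(\delta),\qquad\text{so}\qquad\|\zeta\|_{L^2}\le\sqrt e+C\epsilon .$$
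On $S$ we have $\zeta=\partial_tu$. The complement of $S$ consists of $|k|$ gaps, of total length at most $2\eta$.

On a gap, consider the path $t\mapsto(\phi_H^{\{kt\}})^{-1}u(s,t)$, where $\{\cdot\}$ is the fractional part. Its speed is at most $\kappa|\zeta|$. At one end of the gap it equals $u$, and at the other it equals $\phi_H^{-1}u$. By (3), the distances between the values of $u$ at the two ends of each gap therefore add up to at most
$$|k|\delta+\kappa\sqrt{2\eta}\,\|\zeta\|_{L^2}\le|k|\delta+2\delta\|\zeta\|_{L^2}.\tag{7}$$
Join the arcs of $u(\{s\}\times S)$ by minimal geodesics across the gaps. The resulting loop has length $L\le C(\sqrt e+\epsilon)$. This proves (5).

The integral of the fixed one-form $\alpha=d\psi\circ J$ over any loop of length $L$ is $O(L^2)$. For short loops this follows from Stokes' theorem in a chart, and for the others it is trivial. The geodesics contribute at most a constant times (7). Therefore
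$$\Big|\int_S\alpha(\partial_tu)\,dt\Big|\le C(\delta+\epsilon^2+e).$$
Finally,
$$\Psi'=-\int_S\alpha(\partial_tu)\,dt-\epsilon\int_S\langle\nabla\psi,\nabla g\rangle(u)\,dt+O(\delta).$$
By (5), replacing the second integral by its integrand at $t=0$ changes the right side by $O(\epsilon(\sqrt e+\epsilon))=O(\epsilon^2+e)$. This proves (6). ∎

Say that loops $x_i$ *concentrate at* $m$ if $\int_0^1d(x_i(t),m)\,dt\to0$. Call a compact smooth domain $D\subset M$ *$g$-attracting* if $\nabla g$ points strictly outward along $\partial D$.

**Lemma 3.**

(a) *Any sequence of orbits $x_i$ of $G^{k,g}$ has a subsequence concentrating at a critical point of $g$, namely $\lim x_i(0)$.*

(b) *Let $u_i$ be solutions on tubes labelled $(k,g)$, with $E(u_i)\to0$. Suppose that their initial loops concentrate at $m$ and their final loops at $m'$. If $D$ is $g$-attracting and $m\in D$, then $m'\in D$.*

(c) *Let $u_i$ be solutions on bodies, with $E(u_i)\to0$. Along a subsequence, all boundary loops concentrate at one point.*

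**Proof.** (a) Apply Lemma 2 to the stationary solution, with $\psi=g$. By (6),
$$|\nabla g(x_i(0))|^2\le C(\delta/\epsilon+\epsilon)\to0.$$
Now use (5).

(b) Write $D=\{\psi\le0\}$ with $0$ a regular value, and suppose that $\psi(m')>0$. Choose $0<b<\psi(m')$ and $c>0$ such that $\langle\nabla\psi,\nabla g\rangle\ge c$ on $\{|\psi|\le2b\}$.

We claim that, for large $i$,
$$\Psi(s)\in[b/2,b]\quad\Longrightarrow\quad\Psi'(s)\le C'e(s).$$
By (5), there is a constant $e_0>0$ such that $e(s)\le e_0$ and $\Psi(s)\in[b/2,b]$ force $|\psi(u(s,0))|\le2b$. In that case the claim follows from (6), since $c\epsilon$ dominates $C(\delta+\epsilon^2)$. If $e(s)>e_0$, every term in the upper bound given by (6) is $O(e(s))$. This proves the claim.

The function $\Psi$ is continuous across any breaks. For large $i$ it starts below $b/2$ and ends above $b$. Integrating over a crossing of $[b/2,b]$ gives $E(u_i)\ge b/(2C')$, a contradiction.

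(c) Pass to a subsequence along which the bodies converge. Each collar contains a circle with $e(s)\le E(u_i)$. By (5), these loops concentrate at some point along a subsequence. By Cauchy–Schwarz in $s$, the boundary loop of that collar concentrates at the same point.

Given two boundary circles, choose a fixed thin strip near the spine joining intervals around $t=0$ on the two circles. On this strip $H_\theta=0$, so
$$\int_{\text{strip}}|du_i|\le C\big(\sqrt{E(u_i)}+\epsilon\big)\to0.$$
The average distance between the images of corresponding points at the two ends of the strip thus tends to zero. So the two concentration points coincide. ∎

## 4. Passing to the scale $\epsilon$

We keep energies of order $\epsilon$ and discard larger ones. Fix a nonprincipal ultrafilter on $\mathbb N$. The phrase "for almost all $i$" refers to it.

Let $V_i$ be finite-dimensional $\Lambda$-spaces with bases. A sequence $x_i\in V_i$ is

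* *bounded* if, for some $C$, we have $\nu(x_i)\ge-C\epsilon_i$ for almost all $i$;
* *negligible* if, for every $C$, we have $\nu(x_i)\ge C\epsilon_i$ for almost all $i$.

Let $V_\infty$ be the space of bounded sequences modulo negligible ones. Then $\mathbb K=\Lambda_\infty$ is a field of characteristic two. The space $V_\infty$ is a $\mathbb K$-vector space, possibly of infinite dimension.

Bounded sequences of multilinear maps induce maps on these limits. By (1) and (4), this applies to all our operations and homotopies.

**Lemma 4.** *The group $\mathbb K^\times$ is torsion-free.*

**Proof.** Suppose that $\lambda_i^m-1$ is negligible. The residue field of $\Lambda$ is $\mathbb F_2$, so $\lambda_i=1+y_i$ with $\nu(y_i)>0$ for almost all $i$. Write $m=2^pm'$ with $m'$ odd. Then $\nu(\lambda_i^m-1)=2^p\nu(y_i)$, so $y_i$ is negligible. ∎

**Lemma 5.** *Let $\partial_i:V_i\to V_i$ satisfy $\nu(\partial_i)\ge0$, with $\partial_i^2$ negligible. If $H(V_\infty)\ne0$, there are a cycle $z\in V_\infty$ and a bounded sequence of functionals $\ell$ such that $\ell\partial$ is negligible and $\ell(z)=1$.*

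**Proof.** Choose $r_i>0$ with $\nu(\partial_i^2)\ge2r_i$ and $r_i/\epsilon_i\to\infty$ along the ultrafilter. Smith normal form gives two orthonormal bases $(b_j)$ and $(b_j')$ with $\partial b_j=T^{\lambda_j}b_j'$, where $0\le\lambda_1\le\lambda_2\le\dots\le\infty$. Let $p$ be the number of $j$ with $\lambda_j<r$.

For $j\le p$ we have $\nu(\partial b_j')>r$. So the coordinates of $b_j'$ along $b_1,\dots,b_p$ have positive valuation. Reducing to the residue field, we see that $b_1,\dots,b_p,b_1',\dots,b_p'$ can be completed to an orthonormal basis by some of the $b_l$ with $l>p$. Modulo $T^r$, the map $\partial$ sends $b_j$ to $T^{\lambda_j}b'_j$ for $j\le p$ and kills the rest of this basis.

If an extra vector $b_l$ is present for almost all $i$, take it as $z$. Otherwise $\lambda_p/\epsilon\to\infty$, since $V_\infty$ would be contractible if $\lambda_p=O(\epsilon)$. In that case take $z=b_p$. In both cases let $\ell$ be the coordinate functional of $z$. ∎

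For $V_i=CF(G_i)$, the basis (2) shows directly that
$$z_1,\dots,z_N\text{ are independent in }H(V_\infty),\text{ and they span it iff }\beta(G_i)=O(\epsilon_i)\text{ for almost all }i.\tag{8}$$

## 5. Proof of Proposition 1

### 5.1. A Morse function

Fix a smooth triangulation of $M$. Write $\tau\le\sigma$ if $\tau$ is a face of $\sigma$. A *facet* is a face of codimension one.

Thickening the simplices in order of dimension gives the classical handle decomposition. The handle of $\sigma$ is attached to the handles of its proper faces, and its attaching sphere meets the belt sphere of each facet once, transversely. So there is a Morse function $f$ with one critical point $q_\sigma$ of index $\dim\sigma$ for each simplex, and a gradient-like field $Y$, with these properties:

* a descending trajectory from $q_\sigma$ to $q_\tau$ exists only if $\tau\le\sigma$;
* if $\tau$ is a facet of $\sigma$, there is exactly one such trajectory, and it is transverse.

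Take any linear order extending the face order. By rearrangement [Mi, Theorem 4.1], it is the order of the critical values of a function for which $Y$ is gradient-like. The sublevel sets give nested domains $D_A$, indexed by the initial segments $A$. The field $Y$ points out of $D_A$, and $q_\sigma\in D_A$ exactly when $\sigma\in A$.

If two segments $A'\subset A$ differ by a simplex and one of its facets, then $D_A\setminus\operatorname{int}D_{A'}$ is a product cobordism, by cancellation [Mi, Theorem 5.4].

We have chosen finitely many domains. Since $\omega(Y,X_f)=df(Y)>0$ on their boundaries, there is a compatible $J$ with $JY=X_f$ there. Then $\nabla f=Y$ there, so all the $D_A$ are $f$-attracting. This remains true after a small generic perturbation of $J$. We fix such a $J$.

### 5.2. Locality

For $m\in M$, define the simplex $\sigma(m)$ by requiring that the ascending $\nabla f$-trajectory from $m$ converge to $q_{\sigma(m)}$. In the situation of Lemma 3(b) with $g=f$, we have
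$$\sigma(m')\le\sigma(m).\tag{9}$$
Indeed, let $A$ be the set of faces of $\sigma(m)$. Every image of $D_A$ under the descending flow is $f$-attracting and contains $m$, so it contains $m'$. The ascending trajectory from $m'$ therefore stays in $D_A$, which gives (9).

For $g=-f$ the inequality is reversed, as one sees by substituting $(s,t)\mapsto(-s,-t)$.

Put
$$C^k=CF(G^{k,f})_\infty,\qquad\hat C=CF(G^{1,-f})_\infty.$$
By Lemma 3(a), for large $i$ the orbits fall into clusters, according to the critical point near $x(0)$. Thus $C^k=\bigoplus_\sigma C^k_\sigma$ and $\hat C=\bigoplus_\sigma\hat C_\sigma$ as vector spaces. Each $C^0_\sigma$ is one-dimensional, because $\epsilon f$ is $C^2$-small.

Suppose that a block of the differential, an operation or a homotopy is nonzero in the limit. By (F3), (1) and (4), there are solutions with those asymptotic clusters and with energy $O(\epsilon_i)\to0$, for infinitely many $i$. Lemma 3(c) assigns to each body a point of $M$, and hence a simplex. Along every tube these simplices obey (9) or its reverse. We obtain the following rules.

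**(L1)** For the differentials and products on the $C^k$, and for the unit and associativity homotopies, the output simplex is a face of every input simplex.

**(L2)** The pairing $C^k\otimes C^{-k}\to\mathbb K$, and the homotopy for $\langle xy,z\rangle=\langle x,yz\rangle$, vanish unless the input simplices have a common face.

**(L3)** The differential of $\hat C$ maps $\hat C_\sigma$ into $\bigoplus_{\tau\ge\sigma}\hat C_\tau$. The translation-invariant pairing $\Pi:\hat C\otimes C^{-1}\to\mathbb K$ vanishes on $\hat C_\sigma\otimes C^{-1}_\tau$ unless $\sigma\le\tau$.

**(L4)** For the continuation map $\Phi:\hat C\to C^1$, the input and output simplices are faces of a common simplex. For a vertex $v$, the homotopy between $\langle\Phi\,\cdot,\cdot\rangle$ and $\Pi$ vanishes on $\hat C_\sigma\otimes C_v^{-1}$ unless $\sigma$ and $v$ are faces of a common simplex.

To check the last assertion, let $\sigma_1$ and $\sigma_2$ be the simplices of the continuation body and the pairing body. Then $\sigma\le\sigma_1\ge\sigma_2\le v$. So $\sigma_2=v$, and both $\sigma$ and $v$ are faces of $\sigma_1$. On the part of the homotopy with a single body, the same argument applies with $\sigma_1=\sigma_2$.

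By (L1), any difference $S$ of two simplicial subcomplexes defines a subquotient complex $C^k(S)=\bigoplus_{\sigma\in S}C^k_\sigma$.

### 5.3. The local systems

Put $h^k_\sigma=H(C^k_\sigma)$. If $\tau$ is a facet of $\sigma$, the differential induces a map $\iota_{\sigma\tau}:h^k_\sigma\to h^k_\tau$.

**Lemma 6.** *Each $\iota_{\sigma\tau}$ is an isomorphism.*

**Proof.** Let $A$ be the set of faces of $\sigma$, and let $A'=A\setminus\{\sigma,\tau\}$. Choose an order in which both are initial segments. The region between $D_{A'}$ and $D_A$ is a product. So there is a Morse function $g$ with no critical points in this region, for which both domains are attracting.

By Lemma 3, for either label $(k,f)$ or $(k,g)$, the clusters lying in either domain span a subcomplex of the limit. The continuation maps between the two labels preserve these subcomplexes, and so do the homotopies for their composites. Hence $C^k(\{\sigma,\tau\})$ is homotopy equivalent to the corresponding subquotient for $g$, which is zero. Its acyclicity is the assertion. ∎

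A face of codimension two in $\sigma$ lies in exactly two facets of $\sigma$. The identity $\partial^2=0$ says, in characteristic two, that the resulting square of maps $\iota$ commutes. Any two maximal chains of faces between two given simplices are related by such squares. So the $h^k_\sigma$ and the $\iota_{\sigma\tau}$ define a local system $L^k$ of $\mathbb K$-vector spaces on $M$.

Filter $C^k$ by the dimension of simplices. The $E^1$ page of this finite filtration is the simplicial chain complex with coefficients in $L^k$. With (8), this gives
$$N\le\dim H(C^k)\le\dim H_*(M;L^k).\tag{10}$$
In particular $L^k\neq0$. The same spectral sequence gives two local statements.

* Let $U_\tau=\{\sigma:\sigma\ge\tau\}$ be an open star. The $E^2$ page for $C^k(U_\tau)$ is the local homology of a manifold, concentrated in degree $2n$. Hence projection is an isomorphism
$$H(C^k(U_\tau))\xrightarrow{\ \cong\ }h^k_\sigma\qquad\text{for every top-dimensional }\sigma\ge\tau.\tag{11}$$
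* The closed star $A_v$ of a vertex $v$ is contractible. Hence inclusion is an isomorphism
$$h_v^k\xrightarrow{\ \cong\ }H(C^k(A_v)).\tag{12}$$

By (L1), $R(\tau)=\bigoplus_kH(C^k(U_\tau))$ is a unital associative $\mathbb Z$-graded algebra. The maps (11) form an algebra isomorphism $R(\tau)\to R(\sigma)$. The degree zero part is $\mathbb K\cdot1$.

**Lemma 7.** *For a vertex $v$, we have $R(v)\cong\mathbb K[x,x^{-1}]$ with $x$ of degree one.*

**Proof.** Write $R^k$ for the degree $k$ part of $R(v)$. For $\sigma\in U_v$, the product gives maps $R^k\otimes h^0_\sigma\to h^k_\sigma$ that commute with the maps $\iota$. For top-dimensional $\sigma$ they are isomorphisms, by (11) and the unit property. By Lemma 6 they are then isomorphisms for $\sigma=v$. So, if $p$ spans $h_v^0$, every element of $h_v^{-1}$ has the form $yp$ with $y\in R^{-1}$.

Apply Lemma 5 to $C^{-1}(A_v)$, whose homology is nonzero by (12). We get a cycle $z$ and a functional $\ell$ with $\ell\partial=0$ and $\ell(z)=1$. By (12) we may take $z\in C_v^{-1}$. Write $[z]=yp$.

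By (L3), $\hat C(A_v)=\bigoplus_{\sigma\in A_v}\hat C_\sigma$ is a quotient complex of $\hat C$, and $\Pi$ pairs it with $C^{-1}(A_v)$. By (F4), the matrices of this restricted pairing have inverses of valuation zero. Hence $\ell=\Pi(\hat x,\cdot)$ for a cycle $\hat x\in\hat C(A_v)$.

By (L4), $\Phi$ descends to a chain map $\hat C(A_v)\to C^1(U_v)$, and the homotopy in (L4) descends to $\hat C(A_v)\otimes C_v^{-1}$. Put $x=[\Phi\hat x]\in R^1$. By (L2), the pairings $R^k\otimes h_v^{-k}\to\mathbb K$ are well defined, and
$$\langle xy,p\rangle=\langle x,yp\rangle=\Pi(\hat x,z)=1.$$

So $xy\ne0$ in $R^0=\mathbb K$, and after rescaling $xy=1$. Then $yx$ is an idempotent of $\mathbb K$, and it is nonzero because $x(yx)y=1$. Thus $x$ is invertible, and $R^k=\mathbb Kx^k$ for all $k$. ∎

**Lemma 8.** *Every $L^k$ is the trivial local system of rank one.*

**Proof.** The rank is one by Lemma 7. If top-dimensional simplices $\sigma,\sigma'$ share a facet $\tau$, parallel transport between them is given by the algebra isomorphisms $R(\sigma)\leftarrow R(\tau)\to R(\sigma')$. Every loop in $M$ is homotopic to a succession of such steps. So if $L^1$ has holonomy $\xi:H_1(M;\mathbb Z)\to\mathbb K^\times$, then $L^k$ has holonomy $\xi^k$.

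Consider the algebraic group $X=\mathrm{Hom}(H_1(M;\mathbb Z),\overline{\mathbb K}^\times)$. Let $Z\subset X$ be the Zariski closure of $\{\xi^k:k\in\mathbb Z\}$. It is an algebraic subgroup. The twisted Betti numbers $B_j(\rho)=\dim H_j(M;\rho)$ are upper semicontinuous on $X$. By (10), $\sum_jB_j\ge N$ on all of $Z$.

On a Zariski neighbourhood of $1$ we have $B_j(\rho)\le B_j(1)$ for every $j$. Moreover $B_0(\rho)=0<B_0(1)$ whenever $\rho\ne1$. Since $\sum_jB_j(1)=N$, the point $1$ is isolated in $Z$. Therefore $Z$ is finite and $\xi$ has finite order. By Lemma 4, $\xi=1$. ∎

### 5.4. Constructing the unit

By Lemma 8, both inequalities in (10) are equalities. This has two consequences.

First, by (8), $\beta(G^{k,f})=O(\epsilon)$ for almost all $i$, and the cycles $z_l$ of (2) form a basis of $H(C^k)$.

Second, the spectral sequence degenerates at $E^2$, so the fundamental class survives. Hence the projection $H(C^k)\to h^k_\sigma$ is nonzero for every top-dimensional $\sigma$.

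Fix such a $\sigma$. Among the cycles $z_l$ we can therefore choose
$$x_i\in CF(G^{1,f}),\qquad y_i\in CF(G^{-1,f})$$
whose limits have nonzero images in $h_\sigma^{1}$ and $h_\sigma^{-1}$. These are actual homogeneous Floer cycles, of valuation zero. By Lemma 7, the limit of the cycles $x_iy_i\in CF(G^{0,f})$ has nonzero image in $h^0_\sigma$.

Let $P_i$ be left multiplication by $x_iy_i$ on $CF(G^{0,f})$. It is a chain map, and its matrix has size independent of $i$. By (L1), its limit is triangular with respect to the lines $C^0_\tau=h^0_\tau$. The diagonal entries commute with the isomorphisms $\iota$, so they are all equal. The entry at $\sigma$ is nonzero. By Cramer's rule, $P_i$ is invertible for almost all $i$, and $P_i^{-1}$ is bounded.

Apply $P_i^{-1}$ to the unit cycle to obtain a bounded sequence of cycles $y_i'$. In $QH$ we have, exactly,
$$[x_i]\,[y_iy_i']=1 .$$
Since $QH$ is finite-dimensional, $a_i=[x_i]$ is a homogeneous unit. For almost all $i$,
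$$c(a_i,G^{1,f})\le0,\qquad c(a_i^{-1},G^{-1,f})\le C\epsilon_i .$$
Finally, $G^{1,f}-H$ and $G^{-1,f}-\bar H$ are uniformly $O(\epsilon)$. Hofer continuity gives $\hat\gamma(H_i)=O(\epsilon_i)$ and $\beta(H_i)=O(\epsilon_i)$ for almost all $i$. This proves Proposition 1, and with it Theorem A. ∎

## 6. Proof of Theorem B

By the properties of spectral invariants, $\hat\gamma$ is nonnegative, symmetric, subadditive and conjugation-invariant on the universal cover of $\mathrm{Ham}$. By Theorem A it vanishes on loops, so it descends to $\mathrm{Ham}$. For $d(\phi,\psi)\le\delta_0$,
$$|\hat\gamma(\phi)-\hat\gamma(\psi)|\le\hat\gamma(\phi\psi^{-1})\le C\,d(\phi,\psi).\tag{13}$$
So $\hat\gamma$ extends continuously to $\overline{\mathrm{Ham}}$, with the same properties. Taking $H_i=0$ in Proposition 1 also gives $\beta(0)=0$.

### 6.1. Barcodes

The next lemma is the argument of Kislev–Shelukhin [KS], with $1$ replaced by a unit.

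**Lemma 9.** *The barcodes of $G$ and $G'$ up to shift, and their boundary depths, are within $\hat\gamma(\phi_{G'}\phi_G^{-1})$ of each other.*

**Proof.** We may assume that $G$ and $G'$ are nondegenerate. Let $b>\hat\gamma(\phi_{G'}\phi_G^{-1})$. Let $L$ be a small nondegenerate perturbation of a Hamiltonian representing the path $\phi^t_{G'}(\phi_G^t)^{-1}$. Choose homogeneous cycles $x\in CF(L)$ and $y\in CF(\bar L)$ representing inverse classes, with $\nu(x)+\nu(y)>-b$.

Use the standard product data, whose curvature is arbitrarily small. Multiplication by $x$ and by $y$ gives chain maps $CF(G)\to CF(G')$ and $CF(G')\to CF(G)$. By associativity, their composites are homotopic to multiplication by $yx$ and by $xy$. These two cycles lie in $CF(G_0)$ for an arbitrarily small $G_0$, and both represent $1$.

Since $\beta(0)=0$, each of them differs from the unit cycle by the boundary of a chain of valuation greater than $-b$, once all the perturbations are small enough. So both composites are homotopic to the identity by homotopies of valuation greater than $-b$. After shifting the action on one complex, each of the two maps raises action by at most $b/2$. The stability theorem completes the proof. ∎

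Lemma 9 and (13) prove part 1.

### 6.2. Displaced balls

Let $N_0$ be the number of critical points of some fixed Morse function on $M$.

**Lemma 10.** *If $\phi\in\mathrm{Ham}$ displaces a symplectically embedded closed ball $B$ of radius $r$, then $\pi r^2\le N_0\,\hat\gamma(\phi)$.*

**Proof.** We may assume that $\phi=\phi_H$ is nondegenerate. Put $b=\hat\gamma(\phi)$ and fix $0<h<\pi r^2$. Let $G$ be supported in the interior of $B$, a nonincreasing function of $\pi|z|^2$ with slope greater than $-1$ and with $G(0)=h$.

*Step 1: upper bounds.* We use Ostrover's argument [Os]. Since $\phi$ displaces $B$, the fixed points and the action spectrum of $H\#sG$ do not depend on $s\in\mathbb R$. The spectrum is countable, so $c(a,H\#sG)=c(a,H)$ for every homogeneous unit $a$. The triangle inequality gives
$$c(1,\pm G)\le c(a^{-1},\bar H)+c(a,H).$$
Hence $c(1,\pm G)\le b$. By the triangle inequality and Lemma 9,
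$$|c(a,G)-c(a,0)|\le b\quad\text{for all }a\ne0,\qquad\beta(G)\le2b.\tag{14}$$

*Step 2: a lower bound.* By the disc theorem, we can rescale our fixed Morse function and pull it back by a diffeomorphism, so that the result $g$ equals a constant minus $\pi|z|^2$ on $B$. For small $\lambda>0$, consider
$$G_s=sG+\lambda g,\qquad s\in[0,1].$$
Its 1-periodic orbits are the $N_0$ critical points of $g$, and they are nondegenerate. Only the centre of $B$ has action depending on $s$. That action increases by $sh$, and the index is even.

Take the basis (2) for $G_s$. Let $\Delta_0(s)$ be the valuation of the determinant of the even classes $[z_l]$, relative to a fixed homogeneous basis of $QH_{\rm even}$. Define $\Delta_1(s)$ in the same way for the odd classes. Put
$$\Delta(s)=\Delta_0(s)-\Delta_1(s)+\sum_j(-1)^{|b_j|}\beta_j ,$$
where $|b_j|$ is the parity of the index.

Over the valuation ring, the $[z_l]$ span the lattice $\{a:c(a,G_s)\le0\}$. So if all spectral invariants change by at most $t$, then $\Delta_0-\Delta_1$ changes by at most $Nt$. Together with stability of the bars of each parity, this shows that $\Delta$ is continuous.

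For a change of homogeneous basis, the valuation of the determinant is congruent modulo $\Gamma$ to the change in the sum of the action degrees. Apply this in each parity, first to the orbit basis and the basis (2), and then to the two bases of $QH$. The action degrees of $b_j$ and $b_j'$ differ by $\beta_j$. We obtain
$$\Delta(s)\equiv\text{const}+\sum_{q\in\mathrm{Crit}\,g}(-1)^{|q|}G_s(q)\equiv\text{const}'+sh\pmod\Gamma .$$
Since $\Gamma$ is countable and $\Delta$ is continuous, $\Delta(1)-\Delta(0)=h$.

There are $(N_0-N)/2$ finite bars. So (14) gives
$$h\le Nb+\tfrac12(N_0-N)\cdot2b+O(\lambda)=N_0b+O(\lambda).$$
Let $\lambda\to0$, and then $h\to\pi r^2$. ∎

Displacing a compact set is a $C^0$-open condition, so Lemma 10 extends to $\overline{\mathrm{Ham}}$. With Theorem A it gives
$$d(\phi,\mathrm{id})\ge\min\{\delta_0,\ \pi r^2/(CN_0)\}.$$
The volume of $M$ bounds $r$, so part 2 follows.

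Every homeomorphism other than the identity displaces some ball, so $\hat\gamma$ is nondegenerate on $\overline{\mathrm{Ham}}$. It is therefore a nonconstant continuous function that is constant on conjugacy classes, and no conjugacy class can be dense. This proves part 3.

### 6.3. The spectral norm

We always have $\hat\gamma\le\gamma$.

Suppose that $c_1|_{\pi_2M}=0$. Then the index is an integer grading of $QH$ with values in $[-2n,0]$, and the index zero part is $\Lambda\cdot1$. So every homogeneous unit is a scalar, and $\hat\gamma=\gamma$.

For the monotone $S^2\times S^2$ with factors of area $\lambda$,
$$QH=\Lambda[A,B]/(A^2=B^2=T^\lambda).$$
Up to powers of $T$, its nonzero homogeneous elements are $1$, $A$, $B$, $AB$, $A+B$ and $T^\lambda+AB$. The last two have square zero. The first four are, up to scalars, the Seidel elements of loops of rotations [Sei].

For a Seidel element $a$, we have $c(a,H)+c(a^{-1},\bar H)=c(1,H')+c(1,\bar H')$, where $H'$ generates the same map as $H$ and differs from it by a loop. Hence $\hat\gamma\ge\gamma$. This proves part 4. ∎
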